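\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{Freely rigid subfactors \\ of the free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-amenable subfactor $N\subset L\F_2$ such that, for any tracial von Neumann algebra $P$, every continuous path of automorphisms of $N*P$ starting at the identity is inner on $N$. It follows that $N*P$ is never a free group factor, so no copy of $N$ in $L\F_2$ is freely complemented, and the Nielsen--Schreier theorem fails for II$_1$ factors even after taking free products with $L\F_\infty$. Moreover, $N$ satisfies a Kurosh theorem, its free powers are mutually non-isomorphic, and $L\F_2$ has continuum many subfactors whose free products with $L\F_\infty$ are mutually non-isomorphic.
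\end{abstract}

\maketitle

\section{Introduction}

Subgroups of free groups are free, and much of the work on the free group factors $L\F_n$, $2\leq n\leq\infty$, can be read as an attempt to find out what remains of this fact for von Neumann algebras. The structural results obtained so far make an arbitrary non-amenable subfactor of $L\F_n$ look very much like $L\F_n$ itself. It is solid \cite{O03}, it is strongly solid \cite{OP07}, and it has the Peterson--Thom absorption property \cite{H20,BC22,BoCo23}.

A finer question is which subalgebras $Q\subset L\F_n$ are {\it freely complemented}, in the sense that $L\F_n=Q*P$ for some $P$. It was raised for maximal amenable $Q$ in \cite[Question 5.5]{P18}, and Boutonnet and Popa proposed in \cite{BP23} a large family of MASAs as candidates for a negative answer. They also asked whether the free powers of a non-separable abelian algebra remember the number of components, a problem solved in \cite{BDIP23}.

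In the separable case, recent developments have all gone in the direction of flexibility. OpenAI \cite{OAI26} proved that
\begin{equation}\label{iso}
L\F_t\simeq L\F_2\quad\text{for all } 1<t\leq\infty
\end{equation}
(see \cite{Sh26b} for another proof). The radial MASA and the MASAs arising from maximal cyclic subgroups are freely complemented \cite{Sh26a,Sh26b}, and so are all the MASAs of \cite{BP23}, by \cite{GW26}. Surface groups, and more generally non-abelian limit groups, give rise to $L\F_2$ \cite{Sh26a,GW26}.

Note that by \cite{Dy93}, any amenable $N\subset L\F_2$ satisfies $N*L\F_\infty\simeq L\F_\infty$. So whatever its position, it is at least {\it isomorphic} to a freely complemented subalgebra. The above results suggest that this might hold for every von Neumann subalgebra of $L\F_2$. Such a statement would be a stable form of the Nielsen--Schreier theorem, much weaker than the requirement that non-amenable subfactors be free group factors.

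We show here that it fails, and that there is in fact a rigidity phenomenon inside $L\F_2$. To state the result, let us call an embedding of tracial von Neumann algebras $\pi:B\to M$ {\it $\omega$-complemented} if there is an embedding $\iota$ of $M$ into some ultrapower $(B*P)^\omega$, with $P$ tracial, such that $\iota\circ\pi=\id_B$. The basic examples are the inclusions $B\subset M$ with $M\subset B*P$.

\begin{thm}\label{main}
There exists a $\mathrm{II}_1$ factor $N$, with $L\F_2\subset N\subset L\F_2*L\F_2$, which has the following property. Let $M=N*P$ for an arbitrary tracial von Neumann algebra $P$, or more generally let $N\subset M$ be any $\omega$-complemented inclusion. If $(\alpha_s)_{s\in[0,1]}$ is a pointwise $\|\cdot\|_2$-continuous path of trace preserving automorphisms of $M$ with $\alpha_0=\id$, then each $\alpha_s$ coincides on $N$ with an inner automorphism of $M$. Moreover, $\alpha_s\to\id$ uniformly in $\|\cdot\|_2$ on the unit ball of $N$, as $s\to 0$.
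\end{thm}

\begin{cor}\label{cor}
The factor $N$ has the following properties.
\begin{enumerate}[$(a)$]
\item $N$ is freely indecomposable, and $N*P\not\simeq L\F_2$ for every tracial $P$. Thus no freely complemented subalgebra of a free group factor is isomorphic to $N$.
\item If $N*P=Q_1*Q_2$, with $Q_1,Q_2$ factors, then $N$ can be unitarily conjugated into $Q_1$ or into $Q_2$.
\item The factors $N^{*n}*L\F_\infty$, $0\leq n\leq\infty$, which all embed into $L\F_2$, are mutually non-isomorphic. Moreover, $L\F_2$ has continuum many subfactors whose free products with $L\F_\infty$ are mutually non-isomorphic.
\end{enumerate}
\end{cor}

In particular, $N*L\F_\infty$ embeds into $L\F_2$ and freely absorbs $L\F_\infty$, but is not a free group factor. Taking $P=\C$ in the theorem, we also see that all one-parameter automorphism groups of $N$ are inner. The Kurosh type theorems in \cite{O04,IPP05,HU15} rely on tensor decompositions, central sequences, regular amenable subalgebras or relative property (T), none of which is available in a non-amenable subfactor of $L\F_2$. Note also that some assumption on $N\subset M$ is needed, since the free malleable deformation of $L\F_4$ moves $N$ non-trivially inside $L\F_4*L\F_4$.

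The factor $N$ is an increasing union of copies $N_k$ of a fixed free group factor. The generators of $N_k$ are perturbed by long words in $N_{k+1}$, chosen so that any deformation of $N_{k+1}$ inside a free product forces $N_k$ to oscillate. As the oscillations accumulate, no continuous deformation survives in the limit. This part of the argument is modelled on the use of crooked chains to construct continua without arcs \cite{B51}. On the other hand, $N_{k+1}$ has a finite index extension in which the perturbation can be undone outside a small corner, and this keeps the union inside a free group factor.

The fact that a long word can amplify a well chosen small deformation is at the heart of \cite{OAI26}. Our main task is to find a {\it bounded} number of words that amplify {\it all} deformations of a given arbitrarily small size. For this we will use spectral gap arguments in the spirit of \cite{Po06}, a quantitative form of the asymptotic orthogonality in \cite{Po82}, and the free Hilbert transforms of Mei and Ricard \cite{MR16}. The isomorphism \eqref{iso} is used as a black box, in an essential way.

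\medskip

From now on all embeddings are unital and trace preserving, and $C,c>0$ denote absolute constants, which may change from line to line. Given embeddings $\pi,\pi':B\to M$ and a finite set $E\subset\cU(B)$, put
\[|\pi-\pi'|_E=\max_{e\in E}\|\pi(e)-\pi'(e)\|_2,\qquad d_E(\pi,\pi')=\inf_{w\in\cU(M)}|\pi-\Ad(w)\circ\pi'|_E.\]
We write $d_E$ when the pair is understood. By polynomial approximation, if $E$ generates $B$ and $b\in B$, then $\|\pi(b)-\pi'(b)\|_2\to0$ as $|\pi-\pi'|_E\to0$, uniformly in $M,\pi,\pi'$. We refer to this as {\it uniform continuity}.

We say that $\pi$ is {\it $(E,\eps)$-complemented} if there is an embedding $\iota:M\to(B*P)^\omega$ with $|\iota\circ\pi-\id|_E\leq\eps$. This property and $\omega$-complementation are preserved if we compose $\pi$ with an automorphism of $M$, or replace $M$ by an intermediate subalgebra. An $\omega$-complemented embedding remains so when restricted to a freely complemented subalgebra of $B$. We allow ultrafilters on arbitrary sets, so that an ultraproduct of ultrapowers is an ultrapower. Hence, if $E$ generates $B$, the ultraproduct of a sequence of $(E,1/n)$-complemented embeddings is $\omega$-complemented. Since unitaries lift, $d_E$ commutes with ultraproducts.

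Let $\F$ be a free group, with regular representation $\lambda$, and let $\pi:L\F\to M$ be $\omega$-complemented. The conjugation representation of $\F$ on $L^2(L\F*P)\ominus\C$ permutes an orthonormal basis, with amenable stabilizers. So it is weakly contained in $\lambda$, and the same holds for $\Ad\pi$ on $L^2M\ominus\C$. Since $\|\lambda(f)\|\leq\|\lambda(|f|)\|$, this gives
\begin{equation}\label{temp}
\sum_g f(g)\,\big|\langle\Ad\pi(g)\xi,\eta\rangle-\tau(\xi)\overline{\tau(\eta)}\big|\leq\|\lambda(f)\|\,\|\xi\|_2\|\eta\|_2
\end{equation}
for all finitely supported $f\geq0$ and all $\xi,\eta\in L^2M$. In particular, if $\pi:B\to M$ is $\omega$-complemented and $a,b\in B$ are free Haar unitaries generating a freely complemented subalgebra, then
\begin{equation}\label{gap}
\|\xi-\tau(\xi)\|_2\leq C\max\big(\|[\pi(a),\xi]\|_2,\|[\pi(b),\xi]\|_2\big),\quad\xi\in L^2M.
\end{equation}
Applying this to a unitary that almost realizes $d_E$, we get, for any $\pi'$ and any $E\supset\{a,b\}$,
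\begin{equation}\label{anchor}
|\pi-\pi'|_E\leq C\big(d_E(\pi,\pi')+|\pi-\pi'|_{\{a,b\}}\big).
\end{equation}

Our first lemma amplifies a small deformation by a fixed negative power of its size.

\begin{lem}\label{first}
Let $\F$ be the free group on a set $S$ with $q\geq10^4$ elements. There are $R(q)\geq q$ and $c(q)>0$ such that, for every sufficiently large power $m$ of $q$, one can find $W\subset\F$ with $|W|=R(q)$ and
\[d_{S\cup W}(\pi,\pi')\geq c(q)\sqrt m\,d_S(\pi,\pi')\]
for all $\omega$-complemented $\pi,\pi':L\F\to M$ satisfying $d_S(\pi,\pi')\leq m^{-4}$.
\end{lem}

\begin{proof}
In this proof the constants in $O(\cdot)$ depend only on $q$. Let $R$ be a large power of $q$, to be fixed below in terms of $q$, and write $Rm=q^d$. Take a de Bruijn sequence, i.e., a cyclic word of length $q^d$ in the alphabet $S$ in which each positive word of length $d$ occurs exactly once. Cut it into words $w_1,\dots,w_R$ of length $m$, and let $W$ consist of these words and the $s^{m^2}$, $s\in S$.

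Consider the representation $\rho(g)\xi=\pi(g)\xi\pi'(g)^*$ on $L^2M$ and the operator $\Delta=q^{-1}\sum_{s\in S}(2-\rho(s)-\rho(s)^*)$. Let $\zeta$ be a unit vector and $\kappa^2=\langle\Delta\zeta,\zeta\rangle$. The inequality $\||\xi|-|\eta|\|_2\leq\sqrt2\|\xi-\eta\|_2$ and \eqref{gap} for $\pi'$ give $\||\zeta|-1\|_2=O(\kappa)$. So $\|\zeta-w\|_2=O(\kappa)$ for some unitary $w$, and $d_S=O(\kappa)$. Thus the bottom $\kappa_0^2$ of the spectrum of $\Delta$ satisfies $\kappa_0\leq d_S=O(\kappa_0)$, and we may assume $\kappa_0>0$.

Now choose $\zeta$ in the spectral subspace of $\Delta$ corresponding to $[\kappa_0^2,2\kappa_0^2]$. Then $\kappa\leq2m^{-4}$ and $\|\Delta\zeta\|_2\leq2\kappa^2$. Replacing $\pi'$ by $\Ad(w)\circ\pi'$ and $\zeta$ by $\zeta w^*$, we may assume that $\|\zeta-1\|_2$ and $|\pi-\pi'|_S$ are $O(\kappa)$. By \eqref{anchor}, it is enough to find $g\in W$ with
\begin{equation}\label{goal}
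\|\rho(g)\zeta-\zeta\|_2\geq\sqrt m\,\kappa/2 .
\end{equation}
Put $\xi_s=\rho(s)\zeta-\zeta$, so that $\sum_s\|\xi_s\|_2^2=q\kappa^2$. We have $\langle\rho(s^k)\zeta-\zeta,\zeta\rangle=k\langle\xi_s,\zeta\rangle+O(k^2\kappa^2)$. So if $|\langle\xi_s,\zeta\rangle|\geq\kappa/m$ for some $s$, then $g=s^{m^2}$ satisfies \eqref{goal}. We may therefore assume that $\tau(\xi_s)=O(\kappa/m)$ for all $s$.

{\bf Claim.} If $f\geq0$ is supported on words of length at most $m$ and $s,t\in S$, then
\[\sum_gf(g)|\langle\rho(g)\xi_t,\xi_s\rangle|\leq3\|\lambda(f)\|\,\|\xi_s\|_2\|\xi_t\|_2+O(\kappa^2m^{-2})\|f\|_1.\]

Indeed, let $\xi'_s=\xi_s1_{(m\kappa,\infty)}(|\xi_s|)$. Then $\|\xi_s-\xi_s'\|_\infty\leq m\kappa$ and $\|\xi'_s\|_1=O(\kappa/m)$. For $|g|\leq m$ we have $\|\pi(g)-\pi'(g)\|_2=O(m\kappa)$. Hence replacing $\xi_s,\xi_t$ by $\xi_s',\xi_t'$ changes $\langle(\rho(g)-\Ad\pi(g))\xi_t,\xi_s\rangle$ by $O(m^2\kappa^3)=O(\kappa^2m^{-2})$. Up to this error, $|\langle\rho(g)\xi_t,\xi_s\rangle|$ is thus at most
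\[|\langle\Ad\pi(g)\xi_t,\xi_s\rangle|+|\langle\Ad\pi(g)\xi'_t,\xi'_s\rangle|+|\langle\rho(g)\xi'_t,\xi'_s\rangle|.\]
Any $\xi\in L^2M$ can be written as $|\xi^*|^{1/2}v|\xi|^{1/2}$, with $v$ a partial isometry. So the Cauchy--Schwarz inequality gives
\[2|\langle\rho(g)\xi,\eta\rangle|\leq\langle\Ad\pi(g)|\xi^*|,|\eta^*|\rangle+\langle\Ad\pi'(g)|\xi|,|\eta|\rangle .\]
We use this for the third term. All the vectors that now occur have trace $O(\kappa/m)$, so the claim follows from \eqref{temp}.

Write $w_l=s_{l,0}\cdots s_{l,m-1}$ and $p_{l,i}=s_{l,0}\cdots s_{l,i-1}$, for $0\leq i<m$. Then
\begin{equation}\label{expand}
\sum_l\|\rho(w_l)\zeta-\zeta\|_2^2=\sum_{l,i,j}\langle\rho(p_{l,i}^{-1}p_{l,j})\xi_{s_{l,j}},\xi_{s_{l,i}}\rangle .
\end{equation}
We sort the terms according to $k=|i-j|$. Those with $k=0$ add up to $Rm\kappa^2$. For $k=1$, put $\bar\xi=q^{-1}\sum_s\xi_s$ and note that $q^{-1}\sum_s\rho(s)^*\xi_s=\bar\xi+\Delta\zeta$. These terms therefore add up to
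\[2Rm\operatorname{Re}\langle\bar\xi,\bar\xi+\Delta\zeta\rangle+O(\kappa^2)\geq-2Rm\kappa^4-O(\kappa^2),\]
where the error accounts for the $R$ cuts.

Let $\nu$ be the uniform probability measure on $S$, so that $\|\lambda(\nu)\|=2\sqrt{q-1}/q\leq1/50$. For $2\leq k<d$, each positive word of length $k+1$ occurs at most $Rmq^{-k-1}$ times in the $w_l$. Apply the claim to $f=Rmq^{-2}\,\delta_s*\nu^{*(k-1)}$ and sum over $s,t,k$. We see that these terms contribute at most $\frac6{49}Rm\kappa^2+O(\kappa^2)$ in absolute value.

To treat the remaining terms, put $Z_k=\sum_{l,i}\lambda(p_{l,i}^{-1}p_{l,i+k})$. For $k<d$ we have $\|Z_k\|\leq Rm\,50^{-k}$. For $k\geq d$ the words in this sum are distinct, so Haagerup's inequality \cite{Ha79} gives $\|Z_k\|\leq(k+1)\sqrt{Rm}$. Hence $\sum_{d\leq k<2d}\|Z_k\|\leq m$ for large $m$. Put $Z=\sum_{k\geq2d}Z_k$, $J_l=\sum_i\lambda(p_{l,i})$ and $T=\sum_lJ_l^*J_l$. Then $\|T\|\leq3Rm+2\|Z\|$.

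If $j-i\geq2d$ and $x\in\F$, then either $p_{l,i}^{-1}x$ begins with $p_{l,i}^{-1}p_{l,i+d}$, or $p_{l,j}^{-1}x$ begins with $p_{l,j}^{-1}p_{l,j-d}$. Let $\xi,\eta\geq0$ be unit vectors in $\ell^2\F$. Let $\eta_{l,i}$ and $\xi_{l,j}$ be the restrictions of $\eta$ and $\xi$ to the words with these respective beginnings. The $\eta_{l,i}$ have disjoint supports, and so do the $\xi_{l,j}$. Therefore
\[\langle Z\xi,\eta\rangle\leq\sum_l\Big\langle J_l\xi,\sum_i\lambda(p_{l,i})\eta_{l,i}\Big\rangle+\sum_l\Big\langle\sum_j\lambda(p_{l,j})\xi_{l,j},J_l\eta\Big\rangle\leq2\sqrt{m\|T\|}.\]
Thus $\|Z\|^2\leq12Rm^2+8m\|Z\|$, and so $\|\sum_{k\geq d}Z_k\|\leq C\sqrt R\,m$. By the claim, the terms of \eqref{expand} with $k\geq d$ contribute at most $Cq^2\sqrt R\,m\kappa^2+O(\kappa^2)$. Fix $R$ such that $Cq^2\sqrt R\leq R/8$. Then \eqref{expand} is at least $Rm\kappa^2/2$ for large $m$, which proves \eqref{goal}.
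\end{proof}

Each use of Lemma \ref{first} increases the number of words, so we can only use it a bounded number of times. To reach a displacement of order one, we need to estimate long products of unitaries that are almost in ping-pong position. In the next lemma, $c_0$ and $C$ may depend on $C_4$, which will be an absolute constant in the application.

\begin{lem}\label{product}
Given $C_4\geq 1$, there is $0<c_0\leq1/2$ with the following property. Let $u_1,\dots,u_m\in\cU(M)$ have the same trace $\alpha$, with $m(1-|\alpha|^2)\leq c_0$. Let $\Pi_1,\dots,\Pi_m$ be mutually orthogonal projections on $L^2M$ vanishing on $1$, such that $\Pi_I=\sum_{i\in I}\Pi_i$ has norm at most $C_4$ on $L^4M$ for each interval $I$. Assume that
\[|\langle(u_i-\alpha)\xi,\zeta\rangle|\leq\beta_i\|\xi\|_4\|\zeta\|_4\quad\text{for all }\xi,\zeta\in L^4M\cap\ker\Pi_i,\]
where $\sum_i\beta_i^2\leq2(1-|\alpha|^2)$. Then $|\tau(u_m\cdots u_1)-\alpha^m|\leq C(\sum_i\beta_i)^{1/2}$.
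\end{lem}

\begin{proof}
The constants $C$ below do not depend on $c_0$. We may assume $\alpha>0$, so that $\alpha^m\geq1/2$. Put $b_i=u_i-\alpha$, $\eta_0=1$ and $\eta_i=\alpha^{-i}u_i\cdots u_1$. For an interval $I=(j,k]$ let
\[\sigma_I=|I|(1-\alpha^2),\quad\beta_I=\sum_{i\in I}\beta_i,\quad X_I^2=\sum_{i\in I}\|\Pi_i\eta_{i-1}\|_2^2,\quad \Delta_I=\eta_k-\eta_j=\alpha^{-1}\sum_{i\in I}b_i\eta_{i-1}.\]
Note that $\beta_I\leq\sqrt{2\sigma_I}\leq 1$. We omit the index when $I=(0,m]$.

Since $b_ib_i^*=1-\alpha^2-\alpha(b_i+b_i^*)$, any $\zeta\in L^4M\cap\ker\Pi_i$ satisfies
\[\|b_i^*\zeta\|_2^2\leq(1-\alpha^2)\|\zeta\|_2^2+2\beta_i\|\zeta\|_4^2.\]
Write $\langle b_i\eta_{i-1},\zeta\rangle=\langle b_i(1-\Pi_i)\eta_{i-1},\zeta\rangle+\langle\Pi_i\eta_{i-1},b_i^*\zeta\rangle$ and sum over $i\in I$. We obtain
\begin{equation}\label{leak}
|\langle\Delta_I,\zeta\rangle|\leq C\big(\beta_I\|\zeta\|_4+X_I\sigma_I^{1/2}\|\zeta\|_2+X_I\beta_I^{1/2}\|\zeta\|_4\big),\quad\zeta\in L^4M\cap\ker\Pi_I .
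\end{equation}
Taking $\zeta=1$, we see that the lemma follows from the inequality $X^2\leq\beta$. We prove the latter by induction on $m$, the case $m=1$ being trivial.

Let $I=(j,k]$ be a proper subinterval. The induction hypothesis applies to $u_{j+1},\dots,u_k$, and gives
\[|\tau(u_k\cdots u_{j+1})-1|\leq\sigma_I+C\beta_I^{1/2}\leq C\sigma_I^{1/4}.\]
Hence $\|\Delta_I\|_2\leq C\sigma_I^{1/8}$. Since $\|\Delta_I\|_\infty\leq4$, the vector $e_I=(1-\Pi_I)\Delta_I$ satisfies $\|e_I\|_4\leq C\sigma_I^{1/16}$. Now \eqref{leak} with $\zeta=e_I$ yields
\[\|e_I\|_2^2\leq C\sigma_I^{1/16}(\beta_I+X_I^2).\]
For each $i$, split $(0,i-1]$ into dyadic intervals $I$ of distinct lengths. Then $\Pi_i\eta_{i-1}$ is the sum of the corresponding $\Pi_ie_I$. As the $\Pi_i$ are mutually orthogonal, Minkowski's inequality gives
\[X\leq\sum_{2^j<m}\Big(\sum_{|I|=2^j}\|e_I\|_2^2\Big)^{1/2}\leq Cc_0^{1/32}(\beta+X^2)^{1/2},\]
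where $I$ runs over the dyadic intervals contained in $(0,m-1]$. If $c_0$ is small enough, this implies $X^2\leq\beta$.
\end{proof}

\begin{lem}\label{second}
Given $C'\geq1$, there are $R\geq1$ and $c'>0$ such that, for all sufficiently small $\sigma>0$, one can find words $g_0,\dots,g_R\in\F_3=\langle a,b,z\rangle$ of length at most $4R\sigma^{-4}$ with the following property. If $\pi:L\F_3\to M$ is $\omega$-complemented and $u\in\cU(M)$ satisfies $\sigma/2<\|u-1\|_2<C'\sigma$, then
\[\max_l\|g_l(\pi(a),\pi(b),u\pi(z))-\pi(g_l)\|_2\geq c'.\]
\end{lem}

\begin{proof}
By lifting $u$ from the ultrapower, we may assume that $M=L\F_3*P$ and $\pi=\id$. The space $L^2M$ is spanned by the reduced words $\gamma_0e_1\gamma_1\cdots e_k\gamma_k$, where $k\geq0$, $e_i\in P\ominus\C$, $\gamma_i\in\F_3$, and $\gamma_i\neq1$ for $0<i<k$. For $w\in\F_3$, let $\Lambda_w$ be the projection onto the closed span of those for which $\gamma_0$ begins with $w$.

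By \cite[Theorem 3.5]{MR16}, in any tracial free product, the projection onto the reduced words that begin in a given component is bounded on $L^4$ by an absolute constant. Embedding $\langle b\rangle$ into $\langle b_1\rangle*\langle b_2\rangle$ by $b\mapsto b_1b_2$, as in \cite[Theorem 4.1]{MR16}, we get the same bound for $\Lambda_b$. We take $C_4$ to be twice this bound.

Let $m=\lfloor c_0(C'\sigma)^{-2}\rfloor$ and $I_l=((l-1)m,lm]$. Put
\[g_0=z^{\lfloor\sqrt m\rfloor},\qquad g_l=\prod_{n\in I_l}ba^nza^n\quad(1\leq l\leq R).\]
For $n\in I_l$, let $o_n$ be the product of the factors of $g_l$ preceding $ba^nza^n$. Let $p_n=o_nba^n$ and $u_n=p_nup_n^{-1}$. Then $g_l(a,b,uz)g_l^{-1}=\prod_{n\in I_l}u_n$. The projections
\[\Pi_n=\Lambda_{o_nb}-\Lambda_{p_nza^nb},\quad n\in I_l,\]
are mutually orthogonal and vanish on $1$. Their sum over an interval is a difference of two translates of $\Lambda_b$, so it has norm at most $C_4$ on $L^4M$. Also,
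\[1-\Pi_n=p_n\Lambda^{(n)}p_n^{-1},\quad\text{where }\Lambda^{(n)}=\Lambda_{a^{-n}b^{-1}}+\Lambda_{za^nb}.\]

Call a reduced word $y=\gamma_0e_1\cdots e_k\gamma_k\neq1$ {\it $n$-good} if neither $\gamma_0$ nor $\gamma_k^{-1}$ begins with $a^{-n}b^{-1}$ or $za^nb$. We claim that then $\Lambda^{(n)}y\Lambda^{(n)}=0$. Let $x$ be a reduced word with one of these two beginnings. If $k\geq1$, then $yx$ is reduced and its initial group element is $\gamma_0$. If $y\in\F_3$ contains a letter $b^{\pm1}$, then no such letter cancels in $yx$, so $yx$ and $y$ agree up to their first letter $b^{\pm1}$. If $y\in\langle a,z\rangle$, then multiplication by $y$ preserves the sign of the first letter $b^{\pm1}$ of $x$ and changes what precedes it. In all three cases $\Lambda^{(n)}(yx)=0$.

Put $\alpha=\tau(u)$, and let $\beta_n$ be the $\|\cdot\|_2$-distance from $u-\alpha$ to the span of the $n$-good words. By the above and H\"older's inequality, $|\langle(u_n-\alpha)\xi,\zeta\rangle|\leq\beta_n\|\xi\|_4\|\zeta\|_4$ for $\xi,\zeta\in L^4M\cap\ker\Pi_n$. The projections $\Lambda^{(n)}$, $1\leq n\leq Rm$, are mutually orthogonal and vanish on $1$, so
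\[\sum_{n=1}^{Rm}\beta_n^2\leq\sum_{n=1}^{Rm}\big(\|\Lambda^{(n)}u\|_2^2+\|\Lambda^{(n)}u^*\|_2^2\big)\leq2(1-|\alpha|^2).\]
Since $m(1-|\alpha|^2)\leq m\|u-1\|_2^2\leq c_0$, some $l$ satisfies $\sum_{n\in I_l}\beta_n\leq R^{-1/2}$. For this $l$, Lemma \ref{product} (with the indices reversed) gives
\[|\tau(g_l(a,b,uz)g_l^{-1})|\leq|\alpha|^m+CR^{-1/4}.\]
If $\|u-\alpha\|_2\geq\|u-1\|_2/10$, then $|\alpha|^m\leq\exp(-m\sigma^2/800)$, which is bounded away from $1$ in terms of $C'$. So $g_l$ has the required property, once $R$ is large enough.

Otherwise, let $\theta\in[-\pi,\pi]$ be the argument of $\alpha$. Then $\|u-e^{i\theta}\|_2\leq\|u-1\|_2/7$. For $k=\lfloor\sqrt m\rfloor$ we have $k|\theta|\leq\pi$, and hence
\[\|(uz)^k-z^k\|_2\geq|e^{ik\theta}-1|-k\|u-e^{i\theta}\|_2\geq k\|u-1\|_2/3.\]
So in this case $g_0$ has the required property.
\end{proof}

We now combine Lemmas \ref{first} and \ref{second}. By a {\it gauge} we mean a function of $(\pi,\pi')$ which is the maximum of finitely many positive multiples of functions $d_E$. The point of the next statement is that $R$ and $c_1$ do not depend on $\mu$.

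\begin{lem}\label{amplify}
There are absolute constants $r,R\geq5$ and $0<c_1\leq 1$ with the following property. Let $Y$ be a free basis of $\F_r$. For all sufficiently small $\mu>0$, there are $G\subset\F_r$ with $|G|=R$ and a gauge $D\geq d_Y/\mu$ such that any $\omega$-complemented $\pi,\pi':L\F_r\to M$ with $D(\pi,\pi')=1$ satisfy $d_{Y\cup G}(\pi,\pi')\geq c_1$.
\end{lem}

\begin{proof}
Let $q_0=10^4$, $q_{i+1}=R(q_i)+2$ and $r=q_0+\dots+q_{16}+2$. Put $\mu_i=\mu^{(9/10)^i}$, and let $m_i$ be the largest power of $q_i$ with $m_i^{4}\leq1/\mu_i$.

For each $S_0\subset Y$ with $q_0$ elements, fix a partition $Y=S_0\sqcup Y_1\sqcup\dots\sqcup Y_{16}\sqcup\{a,b\}$ with $|Y_i|=q_i$. Given $S_i$, let $W_i\subset\langle S_i\rangle$ be provided by Lemma \ref{first} with $m=m_i$. Define $S_{i+1}$ by matching all but two of the elements $y\in Y_{i+1}$ with the elements $w\in W_i$, and replacing each such $y$ by $yw$. Then $S_0\cup\dots\cup S_{16}\cup\{a,b\}$ is again a free basis of $\F_r$. Let $D$ be the maximum of $d_Y/\mu$ and of the $d_{S_i}/\mu_i$, over all choices of $S_0$ and all $1\leq i\leq16$.

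Assume that $D(\pi,\pi')=1$. If $d_Y=\mu$, then $d_{S_0}\geq c\mu$ for some $S_0$. To see this, fix $y_1,y_2\in Y$, conjugate $\pi'$ so as to almost realize $d_{\{y_1,y_2\}}$, and apply \eqref{anchor} to all the sets $S_0\supset\{y_1,y_2\}$. So either $d_{S_{16}}=\mu_{16}$ for some choice of $S_0$, or $c\mu_i\leq d_{S_i}\leq\mu_i$ for some choice of $S_0$ and some $i<16$.

Conjugate $\pi'$ so that $|\pi-\pi'|_Y\leq2\mu$. By \eqref{anchor}, any $E$ containing two elements of $Y$ satisfies
\begin{equation}\label{compare}
d_E\leq|\pi-\pi'|_E\leq C(d_E+\mu).
\end{equation}
In the second case, Lemma \ref{first} gives $|\pi-\pi'|_{S_i\cup W_i}\geq c\mu_i^{7/8}$, while $|\pi-\pi'|_{S_i}\leq C\mu_i$. For small $\mu$, we deduce that $|\pi-\pi'|_{S_{i+1}}\geq c\mu_i^{7/8}$. Then $d_{S_{i+1}}\geq c\mu_i^{7/8}>\mu_{i+1}$ by \eqref{compare}, which contradicts $D=1$.

So we are in the first case. Put $\sigma=\mu_{16}$ and note that $\sigma\geq\mu^{1/5}$. By \eqref{compare}, there is $z\in S_{16}$ such that $u=\pi'(z)\pi(z)^*$ satisfies $\sigma\leq\|u-1\|_2<C'\sigma$, with $C'$ absolute. Let $G$ consist of the words given by Lemma \ref{second} for all the triples $(a,b,z)$ that can arise. Their number is bounded by an absolute constant, and we may add words so that it equals this constant. The original words have length at most $C\mu^{-4/5}$, so replacing $\pi(a),\pi(b)$ by $\pi'(a),\pi'(b)$ in one of them costs at most $C\mu^{1/5}$. Hence $|\pi-\pi'|_G\geq c$, and we conclude by \eqref{compare}.
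\end{proof}

\medskip

We fix $r,R,c_1$ as in Lemma \ref{amplify}, and write $Y=\{y_1,\dots,y_r\}$. The next lemma provides the extension in which the long words can be undone. We will use the following standard fact: if $(z_i)$ is a family of free Haar unitaries (resp.\ a circular system) which is free from $P$, and $a_i,b_i\in\cU(P)$, then so is $(a_iz_ib_i)$.

\begin{lem}\label{extension}
Let $n\geq2$ and $\Gamma=\F_r*\langle v\mid v^n=1\rangle$. Consider the subgroups $\Gamma_0=\langle y_1,y_2,v\rangle$ and $\Sigma=\langle\F_r,v\F_rv^{-1}\rangle$. There exist a subalgebra $T\subset L\Gamma_0$, a decomposition $L\Gamma=T*T'$ and an inclusion $L\Gamma\subset T*P$, with $T\simeq T'\simeq P\simeq L\F_2$, such that every unitary in $L\Sigma$ is at $\|\cdot\|_2$-distance at most $\sqrt{8/n}$ from a unitary in $P$.
\end{lem}

\begin{proof}
Let $\theta=\Ad(v)$. By \eqref{iso}, the algebra $\{y_1,y_2\}''$ is generated by $2n^2$ free Haar unitaries $z_{j,k},z'_{j,k}$, with $j,k\in\Z/n\Z$. Put
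\[u_j=z_{j,0}\,\theta(z_{j,1})\cdots\theta^{n-1}(z_{j,n-1}),\]
and define $u_j'$ in the same way from the $z'_{j,k}$. Let $P_1$ be generated by $v,y_3,\dots,y_r$ and the $z_{j,k},z'_{j,k}$ with $k\neq0$. Then the $u_j,u_j'$ are free Haar unitaries which generate a free complement of $P_1$ in $L\Gamma$. Choose a standard circular element $f_j$ generating $\{u_j,u_j'\}''$, and let $T$ be generated by
\[f=n^{-1/2}\sum_jf_jv^j\in L\Gamma_0.\]
The $f_jv^j$ form a circular system that generates a free complement of $P_1$. This remains true after a unitary change of coordinates, so $L\Gamma=T*T'$ with $T'\simeq P_1*L\F_{2n-2}$. By \cite{Dy93} and \eqref{iso}, we have $T'\simeq L\F_2$.

Now let $B=*_k\,\theta^k(L\F_r)$, so that $L\Gamma=B\rtimes_\theta\Z/n\Z$. Write $B=\{y_1,y_2\}''*P_0$, where $P_0$ is generated by $y_3,\dots,y_r$ and the $\theta^k(L\F_r)$, $k\neq0$. We have $\theta^{-k}(u_j)\in\cU(P_0)z_{j,k}\,\cU(P_0)$, and similarly for $u'_j$. Hence the $n^2$ elements $\theta^{-k}(f_j)$ form a circular system that generates a free complement of $P_0$ in $B$. Embed $L\Gamma$ into $M_n(\C)\otimes B$ by
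\[b\mapsto\sum_ke_{k,k}\otimes\theta^{-k}(b)\quad(b\in B),\qquad v\mapsto\sum_ke_{k,k-1}\otimes1.\]
Then $f$ becomes $n^{-1/2}\sum_{j,k}e_{k,k-j}\otimes\theta^{-k}(f_j)$. By Voiculescu's matrix model \cite{V90} (see also \cite{Sh99}), a matrix whose entries form a circular system free from $P_0$ is $*$-free from $P=M_n(\C)\otimes P_0$. Thus $M_n(\C)\otimes B=T*P$, and $P\simeq L\F_2$ by \eqref{iso}. Finally, a unitary $g\in L\Sigma$ becomes a diagonal matrix whose entries $\theta^{-k}(g)$ lie in $P_0$ for $k\neq0,1$. It remains to replace the other two entries by $1$.
\end{proof}

We can now describe one step of the construction. Let $K=4R+2$ and $\cL=L\F_K$, with its canonical generators $X=\{x_1,\dots,x_K\}$. We view $\cL$ as the first component of $\cL*\cL$. Diameters of sets of embeddings of $\cL$ are taken with respect to $d_X$. Given $\varrho>0$, we call a sequence of positive numbers {\it $\varrho$-sparse} if $\delta_1\leq\varrho$ and $\delta_{j+1}\leq\varrho\delta_j$ for all $j$.

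\begin{lem}\label{step}
There are absolute constants $C_0\geq1$ and $0<\varrho\leq1/2$ with the following property. Let $\eta>0$ and let $\delta_1,\dots,\delta_k$ be $\varrho$-sparse. Then there exist embeddings $\phi:\cL\to\cL$ and $\psi:\cL\to\cL*\cL$, both fixing $x_1$ and $x_2$, a $\varrho$-sparse sequence $\delta_1',\dots,\delta'_k$ and $\eps>0$, such that for all $j\leq k$:
\begin{enumerate}[$(a)$]
\item $|\psi\circ\phi-\id|_X\leq\eta$;
\item if $\pi,\pi':\cL\to M$ satisfy $d_X(\pi,\pi')\leq C_0\delta_j'$, then $d_X(\pi\circ\phi,\pi'\circ\phi)\leq C_0\delta_j$;
\item if $(\pi_s)_s$ is a continuous path of $(X,\eps)$-complemented embeddings $\cL\to M$ and $(\pi_s\circ\phi)_s$ has diameter at most $2\delta_j$, then $(\pi_s)_s$ has diameter at most $\delta_j'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_1\geq1$ be a large absolute constant, to be fixed below. Put $C_0=4C_1+2$ and $\varrho=\min(c_1/32,1/(2C_1))$. Apply Lemma \ref{extension} with $n\geq 8/\eta^2$. By \eqref{iso}, we can choose free Haar generators $t_1,\dots,t_K$ of $T$, and identify $L\Gamma$ with $\cL$ in such a way that $t_1=x_1$ and $t_2=x_2$.

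Let $Y'=\{y_1,y_2,vy_3v^{-1},\dots,vy_rv^{-1}\}$. Like $Y$, it is contained in $\Sigma$ and is a basis of a free factor of $\Gamma$. Put $Y''=Y\cup Y'\cup\{v\}$.

{\bf Claim.} If $\pi,\pi':L\Gamma\to M$ are $\omega$-complemented and $d_{Y''}\leq c/n$, then $d_{Y''}\leq C(d_Y+d_{Y'})$.

Indeed, take $e$ slightly larger than $d_Y+d_{Y'}$, and conjugate $\pi'$ so that $|\pi-\pi'|_Y\leq e$. By \eqref{anchor}, $|\pi-\pi'|_{Y'}\leq Ce$. So $\pi(v)^*\pi'(v)$ commutes with $\pi(y_3)$ and $\pi(y_4)$ up to $Ce$. By \eqref{gap}, there is a scalar $\zeta$ of modulus one with $\|\pi'(v)-\zeta\pi(v)\|_2\leq Ce$, and hence $|\zeta^n-1|\leq Cne$. Using \eqref{anchor} again, we have $|\zeta-1|\leq C(d_{Y''}+e)\leq1/n$ if $c$ is small. Together these give $|\zeta-1|\leq Ce$, which proves the claim.

Fix $\eta_0>0$ such that the claim applies when $d_{Y''}\leq\eta_0$, and such that $(4Rk+4)\eta_0\leq c_1/2$. We define by induction on $j$ the numbers $\delta'_j$ and self-adjoint contractions $a_{j,l}\in L\Sigma$, $1\leq l\leq K$. By uniform continuity, we can choose $\delta'_j\leq\varrho\delta'_{j-1}$ (where $\delta_0'=1$) such that $|\pi-\pi'|_X\leq2C_0\delta_j'$ implies, for all $l$,
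\begin{equation}\label{slow}
|\pi-\pi'|_{Y''}\leq\eta_0,\quad\|(\pi-\pi')(t_l)\|_2\leq\delta_j,\quad\Big\|(\pi-\pi')\Big(C_1\sum_{j'<j}\delta_{j'}a_{j',l}\Big)\Big\|_2\leq\delta_j .
\end{equation}
By the claim and uniform continuity, we can then choose $\mu>0$ so small that, for $\omega$-complemented $\pi,\pi'$,
\begin{equation}\label{strict}
d_X\leq\delta'_j\ \text{ and }\ d_Y,d_{Y'}\leq\mu\quad\text{imply}\quad d_X<\delta_j'.
\end{equation}
Apply Lemma \ref{amplify} with this $\mu$ to $Y$ and to $Y'$. We get two gauges $D_j,D'_j$ and $2R$ elements of $\Sigma$, which we list as $g_\beta$, $2R(j-1)<\beta\leq2Rj$.

Write $\Gamma=\Gamma_0*\Gamma_1$, with $\Gamma_1=\langle y_3,\dots,y_r\rangle$. Choose $b_\beta,b'_\beta\in\{y_4,y_5\}$ such that the reduced form of $b_\beta g_\beta b'_\beta$ begins and ends with a non-trivial element of $\Gamma_1$, and put
\[h_\beta=y_3^\beta y_1\,b_\beta g_\beta b'_\beta\,y_1y_3^{-\beta}\in\Sigma .\]
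Let $a_{j,1}=a_{j,2}=0$, and let $a_{j,3},\dots,a_{j,K}$ be the real and imaginary parts of these $2R$ unitaries. This completes the induction.

Any non-trivial reduced word in the $h_\beta$, $1\leq\beta\leq2Rk$, begins and ends with a non-trivial element of $\Gamma_1$. So the group they generate is free from $\Gamma_0$, and its von Neumann algebra is free from $T$. We can therefore define an embedding $\phi:\cL\to L\Gamma=\cL$ by
\[\phi(x_l)=e^{iA_l}t_l,\qquad\text{where }A_l=C_1\sum_{j=1}^k\delta_ja_{j,l}.\]
Since $\|A_l\|\leq1$, the joint spectral measure of left multiplication by $\pi(A_l)$ and right multiplication by $\pi'(A_l)$ is supported in $[-1,1]^2$. It follows that
\begin{equation}\label{exp}
\tfrac12\|(\pi-\pi')(A_l)\|_2\leq\|(\pi-\pi')(e^{iA_l})\|_2\leq\|(\pi-\pi')(A_l)\|_2 .
\end{equation}

To get $(a)$, choose $w_l\in\cU(P)$ with $\|w_l-e^{iA_l}\|_2\leq\eta$ and $w_1=w_2=1$. The $w_lt_l$ are free Haar unitaries that generate a free complement of $P$ in $T*P$. So we can identify $T*P$ with $\cL*\cL$ in such a way that $w_lt_l$ becomes $x_l$. We let $\psi$ be the inclusion $L\Gamma\subset T*P$.

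For $(b)$, conjugate $\pi'$ so that \eqref{slow} holds. Then $\|(\pi-\pi')(A_l)\|_2\leq(1+4C_1)\delta_j$, and so $|\pi\circ\phi-\pi'\circ\phi|_X\leq C_0\delta_j$ by \eqref{exp}.

For $(c)$, consider the gauge $D=\max(D_j,D'_j,d_X/\delta'_j)$. We first show that
\begin{equation}\label{wall}
D(\pi,\pi')=1\quad\text{implies}\quad d_X(\pi\circ\phi,\pi'\circ\phi)\geq3\delta_j
\end{equation}
when $\pi,\pi'$ are $\omega$-complemented. By \eqref{strict}, we must have $D_j=1$ or $D'_j=1$. Conjugate $\pi'$ so that \eqref{slow} holds. By Lemma \ref{amplify}, one of the $g_\beta$ chosen at step $j$ satisfies $\|(\pi-\pi')(g_\beta)\|_2\geq c_1$. Since $h_\beta$ is obtained from $g_\beta$ by adding at most $4Rk+4$ letters, we get $\|(\pi-\pi')(h_\beta)\|_2\geq c_1/2$. Hence $\|(\pi-\pi')(a_{j,l})\|_2\geq c_1/4$ for some $l$, and
\[\|(\pi-\pi')(A_l)\|_2\geq C_1\delta_j(c_1/4-4\varrho)-\delta_j\geq(C_1c_1/8-1)\delta_j.\]
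By \eqref{slow} and \eqref{exp}, we have $|\pi-\pi'|_{\phi(X)}\geq(C_1c_1/16-2)\delta_j$, while $|\pi-\pi'|_{\{x_1,x_2\}}\leq\delta_j$. So \eqref{anchor} gives \eqref{wall}, provided that $C_1$ is large enough.

Taking ultraproducts in \eqref{wall}, we find $\eps>0$ such that, for each $j\leq k$, any two $(X,\eps)$-complemented embeddings with $D=1$ satisfy $d_X(\pi\circ\phi,\pi'\circ\phi)>2\delta_j$. For a path as in $(c)$, the continuous function $(s,s')\mapsto D(\pi_s,\pi_{s'})$ thus vanishes on the diagonal and omits the value $1$. So it is smaller than $1$ everywhere, which proves $(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We construct by induction copies $N_1\subset N_2\subset\cdots$ of $\cL$, with generating sets $X_k$ that all contain $x_1,x_2$. Along with them, we construct embeddings $\psi_k:N_{k+1}\to N_k*\cL$, numbers $0<\eps_k\leq1$ and $\varrho$-sparse sequences $\delta_{k,1},\dots,\delta_{k,k}$. We start with $N_1=\cL$ and $\eps_1=1$.

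Suppose that $N_k$, $\eps_k$ and $\delta_{k,j}$, $j<k$, are given. Extend the sparse sequence by a number $\delta_{k,k}$ so small that
\begin{equation}\label{new}
d_{X_k}(\pi,\pi')\leq C_0\delta_{k,k}\quad\text{implies}\quad d_{X_1\cup\dots\cup X_k}(\pi,\pi')<2^{-k}.
\end{equation}
Apply Lemma \ref{step} to this sequence. Let $N_k\subset N_{k+1}$ be the inclusion given by $\phi$, and put $\psi_k=\psi$, $\delta_{k+1,j}=\delta'_j$ and $\eps_{k+1}=\min(\eps,1)$. By uniform continuity, we can take $\eta$ so small that
\[|\psi_k-\id|_{X_j}\leq2^{-k}\eps_j\quad\text{for all } j\leq k.\]
Let $N$ be the tracial inductive limit of the $N_k$. It is a II$_1$ factor.

For $l\geq k$, define $\iota_{k,l}:N_l\to N_k*\cL^{*(l-k)}$ by $\iota_{k,k}=\id$ and $\iota_{k,l+1}=(\iota_{k,l}*\id)\circ\psi_l$. Then $|\iota_{k,l+1}-\iota_{k,l}|_{X_j}\leq2^{-l}\eps_j$ for $j\leq l$. So as $l\to\infty$, these maps converge pointwise on each $N_j$, and define an embedding
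\[\iota_k:N\to N_k*\cL^{*\infty}\]
which fixes $x_1,x_2$ and satisfies $|\iota_k-\id|_{X_k}\leq\eps_k$. By \eqref{iso}, the map $\iota_1$ realizes $N$ as an intermediate subfactor of $L\F_2\subset L\F_2*L\F_2$, where the first copy of $L\F_2$ is $\{x_1,x_2\}''$.

Now let $N\subset M$ and $(\alpha_s)$ be as in the statement. Composing the embedding $M\to(N*P)^\omega$ with $(\iota_k*\id)^\omega$, we see that $\{x_1,x_2\}''\subset M$ is $\omega$-complemented, and that each $\alpha_s|_{N_k}$ is $(X_k,\eps_k)$-complemented.

Fix $j$. For $k\geq j$, let $n_k$ be the least number of closed intervals into which one can cut $[0,1]$ so that the path $\alpha_s|_{N_k}$ has diameter at most $\delta_{k,j}$ on each of them. This number is finite, by continuity. If we merge consecutive intervals in pairs, then Lemma \ref{step}$(c)$ gives
\[n_{k+1}\leq\lceil n_k/2\rceil .\]
So $n_l=1$ for some $l$, and in particular $d_{X_l}(\alpha_s,\id)\leq C_0\delta_{l,j}$ for all $s$. Going back down with Lemma \ref{step}$(b)$, we obtain $d_{X_j}(\alpha_s,\id)\leq C_0\delta_{j,j}$.

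Thus, for fixed $s$, condition \eqref{new} provides unitaries $w_j\in M$ with $|\alpha_s-\Ad(w_j)|_{X_1\cup\dots\cup X_j}\leq2^{-j}$. By \eqref{gap} applied to $x_1,x_2$, the unitary $w_{j+1}^*w_j$ is within $C2^{-j}$ of the scalars. After multiplication by suitable scalars, the $w_j$ therefore converge to a unitary $w$, and $\alpha_s=\Ad(w)$ on $N$. Finally, \eqref{gap} gives $\|w-\tau(w)\|_2\leq C|\alpha_s-\id|_{\{x_1,x_2\}}$, which proves the uniform convergence.
\end{proof}

\medskip

To deduce the corollary, we use Popa's intertwining relation $\prec$ from \cite[Section 2]{Po03}, and two results about a tracial amalgamated free product $M=Q_1*_BQ_2$. The first is \cite[Theorem 1.1]{IPP05}: if $Q\subset qQ_1q$ satisfies $Q\nprec_{Q_1}B$, then $Q'\cap qMq\subset Q_1$ and $Q\nprec_MQ_2$.

The second concerns $\tilde M=M*_B(B\mathbin{\overline\otimes}L\F_2)$. Let $e^{ih_1},e^{ih_2}$ be the generators of $\F_2$, and let $\theta_t\in\Aut(\tilde M)$ act as $\Ad(e^{ith_j})$ on $Q_j$ and trivially on $L\F_2$. If $\theta_t\to\id$ uniformly on the unit ball of $Q\subset M$, then $Q\prec_MQ_1$ or $Q\prec_MQ_2$ (\cite[Theorem 3.1]{IPP05}; see also \cite[Section 2]{I12}).

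\begin{lem}\label{kurosh}
Let $N\subset M=Q_1*_BQ_2$ be $\omega$-complemented, with $B$ abelian and separable. Then there are $j\in\{1,2\}$ and a non-zero partial isometry $v\in M$ with $vv^*\in N$ and $v^*Nv\subset Q_j$. If $Q_j$ is a factor, then $N$ can be unitarily conjugated into $Q_j$.
\end{lem}

\begin{proof}
Let us first check that $N\subset\tilde M$ is $\omega$-complemented. Take finite dimensional subalgebras $B_k\nearrow B$ and a semicircular system $s_1,s_2$ free from $M$. The two elements $\sum_p\tau(p)^{-1/2}ps_jp$, where $p$ runs over the minimal projections of $B_k$, form an $M$-valued semicircular system with covariance $E_{B_k}$. As $k\to\omega$, they define such a system with covariance $E_B$, which generates a copy of $\tilde M$ together with $M$ \cite{Sh99}. Thus $M\subset\tilde M\subset(M*L\F_2)^\omega$, and the assertion follows.

So Theorem \ref{main} applies to $(\theta_t)$, and $N\prec_MQ_j$ for some $j$. Take projections $p\in N$ and $q\in Q_j$, a normal unital $*$-homomorphism $\vartheta:pNp\to qQ_jq$, and a non-zero partial isometry $v\in pMq$ with $xv=v\vartheta(x)$ for all $x\in pNp$. By \eqref{gap} we have $N'\cap M=\C$, so $vv^*=p$. Since $\vartheta(pNp)$ is a II$_1$ factor and $B$ is abelian, \cite[Theorem 1.1]{IPP05} gives $v^*v\in Q_j$. Hence $v^*Nv\subset Q_j$.

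We may shrink $p$ so that $\tau(p)=1/k$ for an integer $k$. If $Q_j$ is a factor, take partial isometries $a_1,\dots,a_k\in N$ and $b_1,\dots,b_k\in Q_j$ with $a_l^*a_l=p$, $b_l^*b_l=v^*v$ and $\sum_la_la_l^*=\sum_lb_lb_l^*=1$. The unitary $w=\sum_la_lvb_l^*$ then satisfies $w^*Nw\subset Q_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part $(b)$ is a special case of Lemma \ref{kurosh}. The same lemma shows that $N$ has no $\omega$-complemented embedding into $L\F_2=L\Z*L\Z$. If $N=Q_1*Q_2$, it gives a non-zero projection $q$, say in $Q_1$, with $qNq\subset Q_1$. But for any non-zero $y\in Q_2\ominus\C$, the element $qyq$ is non-zero and orthogonal to $Q_1$. So $Q_2=\C$, which proves $(a)$.

For $(c)$, let $A=\{x_1\}''$ and let $M_n=N*_A\cdots*_AN$, with $n$ copies of $N$. Given an at most countable, possibly empty, family $(n_j)_{j\in J}$ of positive integers, put
\[M=L\F_\infty*\big(*_{j\in J}M_{n_j}\big).\]
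We call the copies of $N$ in this formula the {\it vertices} of $M$. Since $N\subset A*L\F_3$, the algebra $M$ embeds into $L\F_\infty\simeq L\F_2$. For the same reason, each vertex $V$ satisfies $V\subset M\subset V*L\F_\infty$. So the vertices are $\omega$-complemented, hence irreducible, and the $M_n$ are factors. It is enough to prove that $M$ determines the family $(n_j)$ up to reindexing.

We claim that any $\omega$-complemented copy $V'\subset M$ of $N$ can be unitarily conjugated into a vertex. If $J$ is finite, this follows by repeated use of Lemma \ref{kurosh}, the component $L\F_\infty$ being excluded by the above. Suppose that $J=\{1,2,\dots\}$. Let $H_k$ be generated by $L\F_\infty$ and the $M_{n_j}$, $j\leq k$. Let $\beta_k\in\Aut(M*L\Z)$ fix $H_k*L\Z$ pointwise, and conjugate the remaining components by the generator of $\Z$. Each $\beta_k$ is joined to the identity by a path that fixes $H_k*L\Z$ pointwise. Running through the $k$'th path back and forth during the time interval $[\frac1{k+1},\frac1k]$, we get a single continuous path on $[0,1]$. So Theorem \ref{main} shows that, for large $k$,
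\[\|E_{H_k}(u)\|_2^2=\tau(\beta_k(u)u^*)\geq1/2\quad\text{for all } u\in\cU(V').\]
Hence $V'\prec_MH_k$. As in the proof of Lemma \ref{kurosh}, we can conjugate $V'$ into $H_k$, and we are back to the case where $J$ is finite.

By \cite[Theorem 1.1]{IPP05}, no vertex can be conjugated into a different one. By the same result, two vertices contain unitarily conjugate diffuse subalgebras if and only if they belong to the same component $M_{n_j}$. Given an isomorphism between two factors of the above form, we apply the claim to it and to its inverse. We obtain mutually inverse maps between the two sets of vertices, which respect the partitions into components. So the two families $(n_j)$ coincide up to reindexing.
\end{proof}

\begin{rem}
$1^\circ$ The inclusion $L\Gamma\subset T*P$ in Lemma \ref{extension} has index $n$, and the construction requires $n\to\infty$. It therefore does not tell us whether a {\it finite index} subfactor $Q\subset L\F_2$ must be isomorphic to $L\F_2$, or even satisfy $Q*L\F_\infty\simeq L\F_\infty$. Also, since $N$ is non-amenable, Corollary \ref{cor} does not bear on the free complementation problem in its original form, which concerns the position of maximal amenable subalgebras.

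$2^\circ$ The proof of Theorem \ref{main} uses the connectedness of $[0,1]$, and gives no information on a single automorphism close to the identity. We do not know whether $N$ can be chosen with countable outer automorphism group, or with trivial fundamental group.
\end{rem}

\end{document}
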